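# The exact exponent of monotone switching networks for directed connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Potechin proved that the smallest monotone switching network for directed $s$–$t$ connectivity on $n$ vertices has size between roughly $n^{\frac1{16}\lg n}$ and $n^{\lg n}$, and asked for the correct constant in the exponent. We show that it is $1/2$: the size lies between $n^{\frac12\lg n-5}$ and $n^{\frac12\lg n+\lg\lg n+O(1)}$. The same bounds hold for monotone formulas and for monotone span programs over every field. In particular, Volkov's upper bound of $(\frac12+o(1))\lg^2 n$ on the monotone depth of directed connectivity is optimal.

## 1. Introduction

### 1.1 Definitions

Throughout, $\lg=\log_2$ and $n\ge2$. Inputs are directed graphs on the vertex set $[n]\cup\{s,t\}$. We consider three models.

- A *monotone switching network* is an undirected multigraph with distinguished nodes $s',t'$, in which each wire is labelled by a possible input edge. It accepts $G$ if the wires labelled by edges of $G$ connect $s'$ to $t'$. Its size is its number of nodes.
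- A *monotone span program* over a field $\mathbb F$ is a list of vectors, each labelled by a possible input edge, together with a nonzero target vector. It accepts $G$ if the target is in the span of the vectors labelled by edges of $G$. Its size is the length of the list.
- A *monotone formula* has AND and OR gates of fan-in two. Its size is its number of leaves.

A device is *sound* if it accepts only graphs containing an $s$–$t$ path.

Let $\mathcal P_{n,\ell}$ be the set of graphs consisting of one simple $s$–$t$ path with $\ell$ edges. Put $\mathcal P_{n,\le\ell}=\bigcup_{j\le \ell}\mathcal P_{n,j}$ and $\mathcal P_n=\mathcal P_{n,\le n+1}$. A monotone device computes directed connectivity exactly when it is sound and accepts all of $\mathcal P_n$.

For a set $I$ of inputs, let $m(I)$, $\mathrm{sp}_{\mathbb F}(I)$ and $\mathrm{fs}(I)$ be the least sizes of a sound monotone switching network, span program and formula accepting all of $I$. Let $\mathrm{dp}(I)$ be the least depth of such a formula. Let $c(I)$ be the analogue of $m(I)$ for Potechin's *certain-knowledge* networks [Pot17, §2]. We need only two facts about these: they are monotone switching networks, and they include the pebbling networks of Section 5.

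Below, $\mu$ denotes any one of the five measures
$$m,\qquad c,\qquad \mathrm{sp}_{\mathbb F},\qquad \mathrm{fs},\qquad 2^{\mathrm{dp}}.$$

### 1.2 Previous results

Write $r=\lceil\lg\ell\rceil$. The main theorem of Potechin [Pot17] states that
$$\frac12\Big(\frac{n}{64(\ell-1)^2}\Big)^{r/2}\le m(\mathcal P_{n,\ell})\le n^r+2,
\qquad
\frac12\,n^{\frac1{16}\lg n-\frac34}\le m(\mathcal P_n)\le n^{\lg n+1}+2. \tag{1}$$
He also proved $c(\mathcal P_n)\ge n^{\frac14\lg n-\frac12}$. In [Pot17, §6] he asked for the exact constants in the exponents of $m(\mathcal P_n)$ and $c(\mathcal P_n)$. His method was later extended to other functions [CP14], to other input graphs [Pot13] and to the average case [FPRC13].

For formulas, Karchmer and Wigderson [KW90] proved a lower bound of $n^{\Omega(\log n)}$. For span programs, $n^{\Omega(\log n)}$ was proved over the reals by Robere, Pitassi, Rossman and Cook [RPRC16], and over every field by Pitassi and Robere [PR18]. The underlying lifting theorem was strengthened by de Rezende et al. [dR+20].

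These lifting arguments do not optimize the constant. They use graphs with $\ell-1$ layers of equal size, and such graphs cannot give a constant above $1/4$. Indeed, recursive halving solves them with a formula of size $(2n/(\ell-1))^r\le n^{\frac14\lg n+O(1)}$.

The best previous upper bound I know is due to Volkov [Vol08]:
$$\mathrm{dp}(\mathcal P_{n,\le\ell})\le \lg n\lg \ell-\tfrac12\lg^2\ell+o(\lg^2n).$$
It implies $m(\mathcal P_n)\le n^{(1/2+o(1))\lg n}$. To my knowledge, no matching lower bound was known for any of the five measures.

### 1.3 New results

All implied constants are absolute unless stated otherwise.

**Theorem 1.** *For each of the five measures $\mu$,*
$$n^{\frac12\lg n-5}\ \le\ \mu(\mathcal P_n)\ \le\ n^{\frac12\lg n+\lg\lg n+O(1)}.$$
*Moreover, for all $2\le \ell\le n+1$,*
$$\lg\mu(\mathcal P_{n,\le\ell})=\lg n\lg\ell-\tfrac12\lg^2\ell+O(\lg n+\lg\ell\,\lg\lg\ell).$$

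Thus both constants in Potechin's question equal $1/2$. The main contribution is the following lower bound.

**Theorem 2.** *Let $2\le\ell\le n/12$ and $r=\lceil\lg\ell\rceil$, and put*
$$\Lambda=\frac1{\ell r}\Big(\frac n{16}\Big)^r2^{-\binom r2}.$$
*Then $\mu(\mathcal P_{n,\ell})\ge2\Lambda$. More generally, if $I$ consists of a fraction $\delta>0$ of $\mathcal P_{n,\ell}$, then $\mu(I)\ge\delta\Lambda/3$.*

Whenever the first lower bound in (1) is nontrivial, $2\Lambda$ exceeds its square. For fixed $\ell$, Theorem 2 and (1) give $m(\mathcal P_{n,\ell})=\Theta_\ell(n^r)$.

We also sharpen Volkov's upper bound and extend it to certain-knowledge networks. His proof has an error term of order $\lg^{3/2}n\,\lg\lg n$, and ours is $O(\lg n\lg\lg n)$.

**Theorem 3.** *Let $2\le\ell\le n+1$ and $r=\lceil\lg \ell\rceil$. Then*
$$\lg\mu(\mathcal P_{n,\le\ell})\le r\lg n-\binom r2+r\lg r+O(\lg n).$$

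### 1.4 Method and credit

The lower bound uses Razborov's rank method [Raz90], which Gál [Gál01] applied to span programs. As in [RPRC16, PR18, dR+20], the matrix comes from a polynomial that witnesses a pebbling lower bound. As in [dR+20], we evaluate that polynomial on equality tests. Two further ingredients give the sharp constant.

The first is a thin bottleneck for reversible pebbling of a line. We adapt it from the analysis of the East model by Chleboun, Faggionato and Martinelli [CFM14], and prove what we need in Section 3.

The second is the main new step, and it removes the layers. We let every position of the path range over all $n$ vertices. The usual argument then fails, because the same vertex can occur at different positions in two paths $x$ and $y$. We erase these matrix entries by multiplying by
$$\prod_{j\ne j'}(x_j-y_{j'}).$$
This factor has very large rank overall. However, we only need its rank on blocks where $x$ and $y$ agree outside a fixed set of $k$ positions. There the rank is at most $k^k$, independently of $n$ and $\ell$.

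The lower bound is self-contained. The upper bound uses the Karchmer–Wigderson theorem, stated in Section 5.

## 2. From devices to vector spaces

A *cut* is a vertex set $R$ with $t\in R$ and $s\notin R$. An edge $u\to v$ *crosses* $R$ if $u\notin R$ and $v\in R$.

Let $W$ be a vector space of functions from cuts to a field. We say that $W$ *certifies* a path $P\in\mathcal P_{n,\ell}$ if there are $w_1,\dots,w_\ell\in W$ such that

- $w_1+\dots+w_\ell$ is the constant function $1$, and
- $w_i(R)=0$ whenever the $i$th edge of $P$ does not cross $R$.

**Lemma 4.** *Take a sound monotone switching network, span program or formula of size $N$. There is a space $W$ over an infinite field, with $\dim W\le N$, that certifies every path the device accepts.*

*Proof.* Start with a span program with target $\tau$, and let $E$ be the span of its listed vectors. Extending the field does not change which graphs are accepted, so we may assume that the field is infinite.

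For a cut $R$, the graph of all edges not crossing $R$ has no $s$–$t$ path, so it is rejected. Hence there is a linear functional $f_R$ with $f_R(\tau)=1$ that vanishes on every listed vector whose label does not cross $R$. Put
$$W=\{R\mapsto f_R(a): a\in E\}.$$
Then $\dim W\le\dim E\le N$. If $P$ is accepted, write $\tau=\sum_i a_i$, where $a_i$ is a combination of vectors labelled by the $i$th edge of $P$. The functions $w_i(R)=f_R(a_i)$ certify $P$.

A switching network with $N$ nodes is equivalent to a span program in $\mathbb Q^N$. A wire between nodes $a$ and $b$ gives the vector $\mathbf e_a-\mathbf e_b$, and the target is $\mathbf e_{s'}-\mathbf e_{t'}$. So again $\dim E\le N$.

A formula with $N$ leaves is equivalent to a series-parallel network with $N$ wires, and hence to a span program with $N$ vectors. ∎

## 3. The bottleneck

Fix $\ell\ge2$. Let $r=\lceil\lg\ell\rceil$ and $U=\{1,\dots,\ell-1\}$. This section concerns only positions along the path.

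### 3.1 A deletion process

For $T\subseteq\{0,\dots,\ell\}$, define $T_0=T$ and
$$T_d=\{b\in T_{d-1}: b-d\notin T_{d-1}\}\qquad(d=1,\dots,\ell-1).$$
So round $d$ deletes each point that has a surviving point exactly $d$ places to its left. Let $\sigma(T)=1$ if $\ell\in T_{\ell-1}$, and $\sigma(T)=0$ otherwise. Note that $\sigma(\{0,\ell\})=1$, and that $\sigma(T)=0$ if $\ell\notin T$.

A *chain with $j$ steps* is a sequence of integer intervals $J_0\subset\dots\subset J_j\subseteq[0,\ell]$ of the following kind. The interval $J_0$ has the form $[i-1,i]$. Each later interval arises from the previous one, say $[a,b]$, by moving one endpoint outward by at least $1$ and at most $b-a$.

Such a chain has exactly $j+2$ distinct endpoints, and its last interval has length at most $2^j$. It *lies in* $T$ if all its endpoints belong to $T$.

**Lemma 5.** *If $i-1,i\in T$ and $\sigma(T)\ne\sigma(T\setminus\{i\})$, then some chain lying in $T$ ends with $[0,\ell]$.*

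*Proof.* Start with $[i-1,i]$ and extend the chain within $T$ for as long as possible. Let $[a,b]$ be the last interval, put $d=b-a$, and suppose that $d<\ell$.

Since the chain cannot be extended, $T$ has no point in $[a-d,a)\cup(b,b+d]$. So every point of $T$ outside $[a,b]$ is at distance more than $d$ from $[a,b]$. During rounds $1,\dots,d$, the parts inside and outside $[a,b]$ therefore evolve independently. The same holds for $T'=T\setminus\{i\}$.

The outside parts of $T$ and $T'$ are equal. Both inside parts contain $a$, because $a\le i-1$. The point $a$ survives the first $d$ rounds, so any point $z\in(a,b]$ is gone after round $z-a$. Thus both inside parts equal $\{a\}$ after round $d$.

It follows that $T_d=T'_d$. Since $d\le \ell-1$, this gives $\sigma(T)=\sigma(T')$, a contradiction. ∎

### 3.2 Critical sets

A chain with $r-1$ steps has $r+1$ endpoints. Its last interval has length at most $2^{r-1}<\ell$, so at most one endpoint belongs to $\{0,\ell\}$. For each such chain, choose $r$ of its endpoints that belong to $U$. Let $\mathcal K$ be the resulting family of $r$-subsets of $U$.

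Call $S\subseteq U$ *critical* if it contains a member of $\mathcal K$.

**Lemma 6.** $\displaystyle |\mathcal K|\le \frac{\ell\,4^{r-1}\,2^{\binom r2}}{(r-1)!}.$

*Proof.* Let $N_j(d)$ count the integer sequences $d=d_0<d_1<\dots<d_j$ in which each term is at most twice the previous one. We claim that
$$N_j(d)\le 2^{\binom{j+1}2}\frac{(d+1)^j}{j!}.$$
This holds for $j=0$. For $j\geq 1$, induction gives
$$N_j(d)=\sum_{d'=d+1}^{2d}N_{j-1}(d')
\le\frac{2^{\binom j2}}{(j-1)!}\int_0^{2d+2}u^{j-1}\,du
=2^{\binom{j+1}2}\frac{(d+1)^j}{j!}.$$

A chain is determined by its first interval, the direction of each step, and the sequence of lengths. Hence $|\mathcal K|\le\ell\,2^{r-1}N_{r-1}(1)$, which gives the bound. ∎

### 3.3 An identity

For $S\subseteq U$, write $\bar S=S\cup\{0,\ell\}$. For $S,D\subseteq U$, define
$$\lambda(S)=(-1)^{|S|}\sigma(\bar S),\qquad p(D)=\sum_{D\subseteq S\subseteq U}\lambda(S).$$
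In particular $\lambda(\emptyset)=1$. For $1\le i\le\ell$, define
$$\gamma_i(S)=\begin{cases}(-1)^{|S|}\big(\sigma(\bar S)-\sigma(\bar S\setminus\{i\})\big)&\text{if } i-1,i\in\bar S,\\ 0&\text{otherwise.}\end{cases}$$

**Lemma 7.**

*(a) If $\gamma_i(S)\ne0$, then $S$ is critical.*

*(b) If $D\subseteq U$, $i-1\in D\cup\{0\}$ and $i\notin D$, then $p(D)=\sum_{D\subseteq S\subseteq U}\gamma_i(S)$.*

*Proof.* (a) By Lemma 5, some chain lying in $\bar S$ ends with $[0,\ell]$. It has at least $r$ steps. Its first $r-1$ steps give a member of $\mathcal K$ contained in $S$.

(b) Every $S\supseteq D$ has $i-1\in\bar S$.

Suppose $i<\ell$. Since $i\notin D$, the supersets of $D$ split into pairs $\{S,S\setminus\{i\}\}$ with $i\in S$. For each pair, $\lambda(S)+\lambda(S\setminus\{i\})=\gamma_i(S)$ and $\gamma_i(S\setminus\{i\})=0$.

Suppose $i=\ell$. Then $\sigma(\bar S\setminus\{\ell\})=0$, so $\gamma_\ell(S)=\lambda(S)$ for every $S\supseteq D$. ∎

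These are statements about integers, so they remain valid in every field.

## 4. Proof of Theorem 2

Assume $2\le\ell\le n/12$. Work over an infinite field $\mathbb F$, and identify the vertices in $[n]$ with $n$ distinct elements of $\mathbb F$.

Let $X$ be the set of injective maps $x:U\to[n]$, with the convention $x_0=s$ and $x_\ell=t$. Our matrices have rows and columns indexed by $X$. A row $x$ represents the path
$$P_x:\ x_0\to x_1\to\dots\to x_\ell,$$
and a column $y$ represents the cut
$$R_y=\{y_1,\dots,y_{\ell-1},t\}.$$
Different columns may represent the same cut. Define
$$D(x,y)=\{j\in U:x_j\ne y_j\},\qquad
\phi(x,y)=\prod_{\substack{j,j'\in U\\ j\ne j'}}(x_j-y_{j'}).$$
Since $x$ is injective, $\phi(x,x)\ne0$.

### 4.1 Two properties of $\phi$

**Lemma 8.** *Suppose that $\phi(x,y)\ne0$ and that $x_{i-1}\to x_i$ crosses $R_y$. Then $i-1\in D(x,y)\cup\{0\}$ and $i\notin D(x,y)$.*

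*Proof.* Since $x_{i-1}\notin R_y$, either $i=1$ or $x_{i-1}\ne y_{i-1}$. Since $x_i\in R_y$, either $i=\ell$ or $x_i=y_{j'}$ for some $j'\in U$. In the latter case, $\phi(x,y)\ne0$ forces $j'=i$. ∎

For $S\subseteq U$, define the matrix
$$B_S(x,y)=\begin{cases}\phi(x,y)&\text{if }D(x,y)\subseteq S,\\0&\text{otherwise.}\end{cases}$$
Put $q=3/n$, so that $\ell q\le1/4$.

**Lemma 9.** *If $|S|=k$, then $\operatorname{rank}B_S\le k!\,q^k|X|$.*

*Proof.* The case $k=0$ is trivial, so let $k\ge1$. The matrix $B_S$ is block diagonal, with one block for each injective map $z:U\setminus S\to[n]$. The rows and columns of that block are the extensions of $z$ in $X$. Their number is
$$(n-\ell+2)(n-\ell+3)\cdots(n-\ell+1+k)\ge(11n/12)^k.$$

Fix a block and consider a factor $x_j-y_{j'}$ of $\phi$. If $j\notin S$, then $x_j=z_j$, so the factor depends only on the column. If $j'\notin S$, then $y_{j'}=z_{j'}$, so it depends only on the row. Such factors rescale rows or columns and cannot increase the rank.

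The remaining factors have product
$$\prod_{j\in S}\ \prod_{j'\in S\setminus\{j\}}(x_j-y_{j'}).$$
This has degree at most $k-1$ in each of the $k$ variables $x_j$, $j\in S$. So it is a sum of at most $k^k$ terms, each a monomial in $x$ times a function of $y$. The block therefore has rank at most $k^k\le e^kk!$.

Summing over the blocks and using $12e/11<3$, we get
$$\operatorname{rank}B_S\le e^kk!\Big(\frac{12}{11n}\Big)^k|X|\le k!\,q^k|X|.\qquad∎$$

Consequently, for every $K\subseteq U$ with $|K|=k$,
$$\frac1{|X|}\sum_{K\subseteq S\subseteq U}\operatorname{rank}B_S
\le\sum_{j\ge0}\frac{\ell^j}{j!}\,(k+j)!\,q^{k+j}
=\frac{k!\,q^k}{(1-\ell q)^{k+1}}
\le \frac43\,k!\Big(\frac4n\Big)^k. \tag{2}$$

Sum (2) over $K\in\mathcal K$ and apply Lemma 6. This gives
$$\frac1{|X|}\sum_{S\text{ critical}}\operatorname{rank}B_S
\le\frac{\ell\,4^{r-1}2^{\binom r2}}{(r-1)!}\cdot\frac43\,r!\Big(\frac4n\Big)^r
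=\frac1{3\Lambda}. \tag{3}$$

### 4.2 The rank argument

**Proposition 10.** *If $W$ certifies a fraction $\delta>0$ of $\mathcal P_{n,\ell}$, then $\dim W\ge(3\delta-1)\Lambda$.*

*Proof.* Define
$$A=\sum_{S\subseteq U}\lambda(S)B_S,\qquad\text{so that}\qquad A(x,y)=\phi(x,y)\,p(D(x,y)).$$
Let $X'\subseteq X$ index the certified paths, and let $A'$ be the submatrix of $A$ with rows in $X'$. We bound the rank of $A'$ from both sides.

*Lower bound.* The matrix $\lambda(\emptyset)B_\emptyset$ is diagonal with nonzero diagonal entries, so it has rank $|X|$. By (2) with $K=\emptyset$, the ranks of all the other $B_S$ add up to at most $|X|/3$. Hence $\operatorname{rank}A\ge\frac23|X|$. Deleting $(1-\delta)|X|$ rows leaves
$$\operatorname{rank}A'\ge\big(\delta-\tfrac13\big)|X|. \tag{4}$$

*Upper bound.* For each $x\in X'$, choose $w^x_1,\dots,w^x_\ell\in W$ certifying $P_x$. We claim that for all $x\in X'$, $y\in X$ and $i$,
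$$A(x,y)\,w_i^x(R_y)=\sum_{S\subseteq U}\gamma_i(S)\,B_S(x,y)\,w_i^x(R_y). \tag{5}$$
If $\phi(x,y)=0$ or $w^x_i(R_y)=0$, both sides vanish. Otherwise the $i$th edge of $P_x$ crosses $R_y$. By Lemma 8, Lemma 7(b) applies to $D=D(x,y)$. Multiplying its conclusion by $\phi(x,y)w_i^x(R_y)$ gives (5).

Now sum (5) over $i$, using $\sum_i w_i^x=1$ and Lemma 7(a). We obtain
$$A'(x,y)=\sum_{S\text{ critical}}B_S(x,y)\,M_S(x,y),
\qquad\text{where}\quad M_S(x,y)=\sum_{i=1}^\ell\gamma_i(S)\,w_i^x(R_y).$$
Every row of $M_S$ has the form $y\mapsto w(R_y)$ with $w\in W$. Thus $\operatorname{rank}M_S\le\dim W$. The rank of an entrywise product is at most the product of the ranks, so (3) gives
$$\operatorname{rank}A'\le\dim W\sum_{S\text{ critical}}\operatorname{rank}B_S\le\frac{|X|\dim W}{3\Lambda}.$$
Comparing this with (4) proves the proposition. ∎

*Proof of Theorem 2.* Since $c\ge m$ and $2^{\mathrm{dp}}\ge\mathrm{fs}$, Lemma 4 reduces the theorem to a lower bound on $\dim W$. Proposition 10 with $\delta=1$ gives the first assertion.

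For the second, suppose that $W$ certifies at least a fraction $\delta$ of the paths. For a permutation $\pi$ of $[n]$, extended to fix $s$ and $t$, put
$$\pi W=\{R\mapsto w(\pi^{-1}R):w\in W\}.$$
This space certifies $\pi P$ whenever $W$ certifies $P$.

Take $k=\lceil1/\delta\rceil\le2/\delta$ independent uniform permutations. The space $\pi_1W+\dots+\pi_kW$ certifies each fixed path with probability at least $1-(1-\delta)^k\ge1-1/e$. So for some choice of the permutations, it certifies at least this fraction of all paths. Proposition 10 gives $k\dim W\ge(2-3/e)\Lambda\geq\frac23\Lambda$. Hence $\dim W\ge\delta\Lambda/3$. ∎

## 5. Proof of Theorem 3

As in [Vol08], we use the fact that a long path can be split at vertices taken from a small random sample. To reduce the error term, we split within a narrow window around the midpoint. We also bound only the total sampling cost along each branch, instead of the cost at every level.

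### 5.1 Splitting a path

Let $h=r+1$. Put $\ell_0=1$, and for $1\le k\le h$ put
$$\omega_k=\Big\lceil\frac{2^k}{2h}\Big\rceil,\qquad
\ell_k=2\ell_{k-1}-\omega_k+1,\qquad
g_k=\Big\lceil\frac n{\omega_k}\Big\rceil.$$
We have $\ell_k/2^k\ge\ell_{k-1}/2^{k-1}-1/(2h)$. Hence $\ell_k\ge2^{k-1}$ for all $k\le h$, and in particular $\ell_h\ge\ell$. Also $\omega_k\le2^{r-1}\le n$, so
$$g_k\le 2n/\omega_k\le 4hn/2^k. \tag{6}$$

Suppose that a path $Q$ has length $d$ with $\ell_{k-1}<d\le\ell_k$. Its *level-$k$ window* is the set of vertices that split it into two parts of length at most $\ell_{k-1}$. These are internal vertices of $Q$, and there are $2\ell_{k-1}-d+1\ge\omega_k$ of them.

A *table* consists of $h$ infinite sequences over $[n]$, each containing every element of $[n]$. The $k$th sequence is divided into blocks of $g_k$ entries, numbered $1,2,\dots$.

A table, a path $P\in\mathcal P_{n,\le\ell}$ and a string $\beta\in\{0,1\}^h$ determine a *run*. Start with $Q=P$, and for $k=h,h-1,\dots,1$ do the following.

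- If $Q$ has length at most $\ell_{k-1}$, set $j_k=0$ and leave $Q$ unchanged.
- Otherwise, let the *split vertex* be the first entry of the $k$th sequence that lies in the level-$k$ window of $Q$. Let $j_k$ be its block number. Split $Q$ at this vertex, and keep the first or second part according to $\beta_k$.

After level $k$, the length of $Q$ is at most $\ell_{k-1}$. So the run ends with a single edge. Call the table *good for $P$* if $\sum_kj_k\le5h$ for every $\beta$.

**Lemma 11.** *There is a list of $N_0=\lceil\ell\lg(n+1)\rceil$ tables that contains a good table for every $P\in\mathcal P_{n,\le\ell}$.*

*Proof.* Choose all entries independently and uniformly. Almost surely this gives a table. Fix $P$ and $\beta$.

The sequences numbered above $k$ determine the path $Q$ at the start of level $k$. Condition on them. If a split occurs, each block misses the window with probability at most $(1-\omega_k/n)^{g_k}\le1/e$. Whether or not a split occurs, the conditional expectation of $2^{j_k}$ is therefore at most
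$$\sum_{j\ge1}2^je^{-(j-1)}=\frac2{1-2/e}<8.$$
Hence $\mathbb E\,2^{\sum_kj_k}\le8^h$, and Markov's inequality gives $\Pr[\sum_kj_k>5h]\le4^{-h}$.

By a union bound over $\beta$, the table fails to be good for $P$ with probability at most $2^{-h}\le1/2$. There are at most $(n+1)^{\ell-1}<2^{N_0}$ paths, so $N_0$ independent tables succeed with positive probability. ∎

Fix such a list. A run that uses a table from the list that is good for its path has the following *transcript*. First record the index of the table. Then, at each level, record $j_k$ in unary, using $j_k+1$ bits. If $j_k>0$, also record the position of the split vertex in its block and the bit $\beta_k$.

Transcripts are prefix-free, and a transcript determines the split vertices. By (6), their maximum length $\Delta$ satisfies
$$\begin{aligned}
\Delta&\le\lceil\lg N_0\rceil+7h+\sum_{k=1}^h\lceil\lg g_k\rceil\\
&\le\lceil\lg N_0\rceil+8h+h\lg(4hn)-\binom{h+1}2\\
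&= r\lg n-\binom r2+r\lg r+O(\lg n).
\end{aligned}\tag{7}$$

### 5.2 Formulas and span programs

We use the following theorem of Karchmer and Wigderson [KW90]. Suppose Alice holds a graph from a set $I_1$ and Bob holds a graph from a set $I_0$. Suppose also that a deterministic protocol using at most $\Delta$ bits always identifies an edge present in Alice's graph and absent from Bob's. Then some monotone formula of depth at most $\Delta$ accepts $I_1$ and rejects $I_0$.

Let Alice hold $P\in\mathcal P_{n,\le\ell}$, and let Bob hold a graph $G$ with no $s$–$t$ path. Alice chooses a good table, and the players generate a transcript in which Bob supplies the bits $\beta_k$. He keeps the second part if the split vertex is reachable from $s$ in $G$, and the first part otherwise.

Throughout the run, the first vertex of $Q$ is reachable from $s$ in $G$ and the last is not. Both players know these two vertices. The final edge therefore belongs to $P$ but not to $G$.

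Thus $\mathrm{dp}(\mathcal P_{n,\le\ell})\le\Delta$. Since $\mathrm{sp}_{\mathbb F}\le\mathrm{fs}\le2^{\mathrm{dp}}$, Theorem 3 holds for these three measures.

### 5.3 Certain-knowledge networks

For each transcript, take all subsets of its set of split vertices. Let $\mathcal Z$ be the resulting family, so that $|\mathcal Z|\le2^{\Delta+h}$.

The *pebbling network* on $\mathcal Z$ has node set $\mathcal Z\cup\{t'\}$, with $s'=\emptyset$. For each $Z\in\mathcal Z$ and $u\in Z\cup\{s\}$, it has

- a wire labelled $u\to v$ between $Z$ and $Z\cup\{v\}$, whenever $v\in[n]\setminus Z$ and $Z\cup\{v\}\in\mathcal Z$;
- a wire labelled $u\to t$ between $Z$ and $t'$.

This is a certain-knowledge network [Pot17, §2.3], with knowledge set $\{s\to v:v\in Z\}$ at node $Z$. It is sound: until a walk from $s'$ first reaches $t'$, every node it visits consists of vertices reachable from $s$ in the input.

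To see that it accepts $P\in\mathcal P_{n,\le\ell}$, fix a good table for $P$ and use Bennett's reversible recursion [Ben89]. Regard a node $Z$ as having pebbles on $Z\cup\{s\}$. We define a procedure $\mathrm{Flip}(Q,k)$. It assumes that the first vertex of $Q$ is pebbled and that the interior of $Q$ is empty. Its only net effect is to toggle the pebble on the last vertex of $Q$.

- If $k=0$, then $Q$ is a single edge, and one move suffices.
- If $Q$ is not split at level $k$, call $\mathrm{Flip}(Q,k-1)$.
- If $Q$ is split into $Q'$ followed by $Q''$, call $\mathrm{Flip}(Q',k-1)$, then $\mathrm{Flip}(Q'',k-1)$, then $\mathrm{Flip}(Q',k-1)$ again.

Execute $\mathrm{Flip}(P,h)$ until $t$ is first pebbled. At every moment, each pebbled vertex of $[n]$ is the split vertex of a call on the recursion stack. The calls on the stack belong to a single run, so the set of these vertices lies in $\mathcal Z$. The execution is therefore a walk from $s'$ to $t'$ with all labels in $P$.

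Hence $m(\mathcal P_{n,\le\ell})\le c(\mathcal P_{n,\le\ell})\le2^{\Delta+h}+1$. Together with (7), this proves Theorem 3. ∎

## 6. Proof of Theorem 1

Write $\nu=\lg n$. The lower bound $n^{\nu/2-5}$ is trivial for $n<32$. For $n\ge32$, apply Theorem 2 with $r=\lfloor\nu\rfloor-4$ and $\ell=2^r\le n/16$. Then $|\nu-\frac92-r|\le\frac12$, and
$$\begin{aligned}
\lg\Lambda&=r\big(\nu-\tfrac92\big)-\tfrac12r^2-\lg r\\
&=\tfrac12\big(\nu-\tfrac92\big)^2-\tfrac12\big(\nu-\tfrac92-r\big)^2-\lg r\\
&\ge\tfrac12\nu^2-\tfrac92\nu+10-\lg\nu\\
&\ge\tfrac12\nu^2-5\nu.
\end{aligned}$$
Thus $\mu(\mathcal P_n)\ge\mu(\mathcal P_{n,\ell})\ge n^{\frac12\lg n-5}$. The upper bound on $\mu(\mathcal P_n)$ is Theorem 3 with $\ell=n+1$.

For general $\ell$ and $r=\lceil\lg\ell\rceil$, we have
$$r\lg n-\binom r2=\lg n\lg\ell-\tfrac12\lg^2\ell+O(\lg n).$$
Theorem 3 gives the upper estimate for every $\ell$, and Theorem 2 gives the lower estimate for $\ell\le n/12$. For larger $\ell$ and $n\ge24$, apply Theorem 2 with path length $\lfloor n/12\rfloor$. This changes $\lg\ell$ by $O(1)$, and so changes the main term by $O(\lg n)$. The cases $n<24$ are absorbed in the implied constant. ∎

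The two bounds on $m(\mathcal P_n)$ still differ by a factor of $n^{\lg\lg n+O(1)}$. Whether the $\lg\lg n$ term is necessary remains open.
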